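\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\setlist{nosep}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{claimproof}{\noindent\textit{Proof of claim:}}{\hfill$\blacklozenge$\medskip}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\odd}{odd}

\begin{document}
\title[Hypergraphs with bounded codegree]{The chromatic index of hypergraphs with bounded codegree: the full degree range and all extremal examples}
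\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kang, Kelly, K\"uhn, Methuku and Osthus proved that if $n$ is large in terms of $\eps>0$, then every $n$-vertex hypergraph with maximum codegree at most $t$ and maximum degree at most $(1-\eps)tn$ has list chromatic index at most $tn$. For the ordinary chromatic index we remove the $\eps$: for all large $n$ and all $t\geq1$, maximum codegree at most $t$ and maximum degree at most $tn$ suffice. We also determine every such hypergraph which needs $tn$ colours. For $t=1$, this gives a new proof of the Erd\H{o}s-Faber-Lov\'asz Conjecture for large $n$, and it solves the problem of characterising the extremal examples.
\end{abstract}
\maketitle

\section{Introduction}
Many colouring problems ask how far a local restriction controls the number of colours needed globally. For example, Vizing's theorem implies that the edges of an $n$-vertex multigraph can be properly coloured with $tn$ colours if no pair of vertices is joined more than $t$ times. In this paper we show that for large $n$ the same bound holds when edges of all sizes are allowed, and we determine when it is attained (Theorem~\ref{main}).

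\subsection{Colouring hypergraphs with bounded codegree}
A \emph{hypergraph} $\cH$ is a finite multiset of non-empty subsets (\emph{edges}) of a vertex set. Its \emph{maximum degree} $\Delta(\cH)$ is the largest number of edges containing one vertex, and its \emph{maximum codegree} $\Delta_2(\cH)$ is the largest number containing two distinct vertices. We write $\chi'(\cH)$ for its \emph{chromatic index}, the least number of matchings into which it can be partitioned, and $\chi'_\ell(\cH)$ for its list chromatic index.

In 1972, Erd\H{o}s, Faber and Lov\'asz conjectured that an $n$-vertex hypergraph with $\Delta_2(\cH)\le1$ and $\Delta(\cH)\le n$ has $\chi'(\cH)\le n$. Kahn~\cite{Kahn92} proved this asymptotically, and Kang, Kelly, K\"uhn, Methuku and Osthus~\cite{EFL} proved it for large $n$. Answering a question of Erd\H{o}s~\cite{Erdos}, the latter authors also treated larger codegrees.

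\begin{theorem}[{\cite[Theorem 1.3]{KKKMO}}]\label{old}
Let $\eps>0$, let $n$ be sufficiently large in terms of $\eps$, and let $t\geq1$. Every $n$-vertex hypergraph $\cH$ with $\Delta_2(\cH)\le t$ and $\Delta(\cH)\le(1-\eps)tn$ satisfies $\chi'_\ell(\cH)\le tn$, with equality only for $t$-fold projective planes.
\end{theorem}

Here the \emph{$t$-fold} version of a hypergraph has $t$ copies of each edge. The only degree condition which is necessary for this bound is $\Delta(\cH)\le tn$, and the codegree condition already implies it when there are no edges of size one. For $t\geq2$, the best bound we know of in this full range is $(1+o(1))tn$, which follows from Kahn's argument (see~\cite[Section 3]{KKKMO}).

\subsection{The extremal examples}\label{sec:examples}
Several further extremal examples appear once the degree may be close to $tn$. A \emph{near-pencil} on $V$ consists of an edge $V\setminus\{u\}$ and all pairs containing $u$. Given $t$, we call a hypergraph $\cH$ on an $n$-vertex set $V$ \emph{exceptional} if it has no edge of size one, $\Delta_2(\cH)\le t$, and one of the following holds.
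\begin{enumerate}[label=(E\arabic*)]
\item\label{E1} $\cH$ is a $t$-fold projective plane on $V$.
\item\label{E2} $\cH$ is a $t$-fold near-pencil on $V$.
\item\label{E3} $n$ is odd and $\sum_{e\in\cH}\lfloor|e|/2\rfloor>(tn-1)(n-1)/2$.
\item\label{E4} $t=1$, and $\cH$ consists of an edge $e$ with $n-|e|$ odd and all pairs not contained in $e$.
\end{enumerate}
Every exceptional hypergraph needs at least $tn$ colours. In~\ref{E1} and~\ref{E2} there are $tn$ pairwise intersecting edges. In~\ref{E3} each matching contributes at most $(n-1)/2$ to the sum. In~\ref{E4} the vertices outside $e$ have degree $n-1$, so with $n-1$ colours the class of $e$ would contain a perfect matching of the odd set $V\setminus e$.

The examples~\ref{E1}, \ref{E2} and~\ref{E4} are known, as are the overfull graphs in~\ref{E3}; see~\cite{EFL,survey}. Note that~\ref{E3} does not force $\cH$ to contain an overfull graph. Indeed, let $n$ be odd and replace $a$ edge-disjoint triangles of $K_n$ by triples. Then~\ref{E3} holds for $a<(n-1)/4$, while the remaining graph is overfull only for $a<(n-1)/6$.

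\subsection{New results}
Our main result covers the whole degree range and shows that the list above is complete.

\begin{theorem}\label{main}
There exists $n_0$ such that the following holds for all $n\geq n_0$ and $t\geq1$. If $\cH$ is an $n$-vertex hypergraph with $\Delta_2(\cH)\le t$ and $\Delta(\cH)\le tn$, then $\chi'(\cH)\le tn$. Moreover, $\chi'(\cH)=tn$ if and only if $\Delta(\cH)=tn$ or deleting all edges of size one from $\cH$ leaves an exceptional hypergraph.
\end{theorem}

For $t=1$, the first assertion is the main theorem of~\cite{EFL}, which our proof does not use. The second assertion characterises the extremal examples for the Erd\H{o}s-Faber-Lov\'asz Conjecture, a problem left open in~\cite{KKKMO,survey}. For simple graphs this characterisation is a case of the Overfull Conjecture, proved by Plantholt~\cite{Plantholt}; a proof of the whole Overfull Conjecture for large graphs was recently announced in~\cite{CFS}.

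Passing to the dual hypergraph gives the following statement in the language of Erd\H{o}s's question.

\begin{corollary}
Let $n\geq n_0$ and $t\geq1$. The union of $n$ complete graphs, each with at most $tn$ vertices and any two sharing at most $t$ vertices, has chromatic number at most $tn$.
\end{corollary}

We will deduce Theorem~\ref{main} from the following result.

\begin{theorem}\label{reduced}
There exists $n_0$ such that the following holds for all $n\geq n_0$ and $t\geq1$. If $\cH$ is an $n$-vertex hypergraph with $\Delta_2(\cH)\le t$ and no edge of size one, and $\cH$ is not exceptional, then $\chi'(\cH)\le tn-1$.
\end{theorem}

We stress that our results concern the ordinary chromatic index, so they do not contain the list colouring assertion of Theorem~\ref{old}. We have not been able to prove $\chi'_\ell(\cH)\le tn$ in the full range. For $t=1$ this is the list version of the Erd\H{o}s-Faber-Lov\'asz Conjecture, which to our knowledge remains open.

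\subsection{Organisation of the paper}
Section~\ref{sec:notation} fixes notation and Section~\ref{sec:overview} outlines the proof. Section~\ref{sec:large} collects the results we need on large edges. Section~\ref{sec:few} deals with two cases in which small edges are rare. For the remaining case, we show in Section~\ref{sec:complete} that certain partial colourings can be completed, and we construct one in Section~\ref{sec:frame}. Section~\ref{sec:proofs} contains the proofs of Theorems~\ref{main} and~\ref{reduced}.

\section{Notation}\label{sec:notation}
Throughout, we fix constants
\[
0<1/n_0\ll1/r_0\ll1/r_1\ll\eta\ll\beta\ll\rho\ll\mu\ll\delta\ll\gamma\ll1,
\]
where $r_0,r_1$ are integers and each constant is sufficiently small in terms of those to its right. We let $n\geq n_0$ and $t\geq1$, and we put $q:=tn-1$. Until Section~\ref{sec:proofs}, $\cH$ is a hypergraph on an $n$-vertex set $V$ with $\Delta_2(\cH)\le t$ and no edge of size one. An event holds \emph{with high probability} if its probability tends to $1$ as $n\to\infty$, uniformly in $t$. We use the standard inequalities of Chernoff, Hoeffding and McDiarmid.

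An edge is a \emph{singleton}, a \emph{graph edge} or \emph{long} if its size is one, two or at least three, respectively. An edge $e$ is \emph{small} if $|e|\le r_1$, \emph{medium} if $r_1<|e|\le r_0$, and \emph{large} if $|e|>r_0$. It is \emph{huge} if $|e|\geq(1-\delta)n$. A hypergraph on $V$ is \emph{plane-like} if more than $(1-\delta)tn$ of its edges have size $(1\pm\delta)\sqrt n$. We write $h(v)$ for the number of long edges of $\cH$ containing $v$, and $\odd(\cH)$ for the number of edges of odd size.

Graphs may have parallel edges but no loops. In a graph $G$, we write $d_G(v,X)$ for the number of edges from $v$ to $X$, and $e_G(X,Y)$ for the number between disjoint sets $X$ and $Y$. All colourings are proper edge-colourings. A colour class \emph{covers} the vertices of its edges and \emph{misses} the others. For a function $f$ on $V$, we put $f(X):=\sum_{v\in X}f(v)$.

Each pair of vertices has $t$ \emph{slots}. Every edge containing the pair \emph{occupies} a different one of them, and the rest are \emph{empty}. A vertex lies in $t(n-1)\le q$ slots, so for every positive integer $r$,
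\begin{equation}\label{degree}
\text{each vertex lies in at most $q/r$ edges of size greater than $r$.}
\end{equation}
We think of a vertex $v$ as owning $s(v):=q-d_\cH(v)$ distinguishable \emph{units}. Counting the slots at $v$ gives
\[
s(v)=t-1+x(v),\quad\text{where}\quad x(v):=|\{\text{empty slots at }v\}|+\sum_{e\ni v}(|e|-2).
\]
Accordingly, $v$ has $t-1$ \emph{basic} units and $x(v)$ \emph{extra} units. The latter come from \emph{sources}: an empty slot supplies one unit to each of its two vertices, and a long edge $e$ supplies $|e|-2$ units to each of its vertices. We put $\sigma:=x(V)$. Note that
\begin{equation}\label{excess}
\text{$h(v)\le x(v)$, and all but at most $2x(v)$ slots at $v$ are occupied by graph edges.}
\end{equation}
Since $s(V)=nq-\sum_e|e|$,
\begin{equation}\label{overfull}
\text{for odd $n$, \ref{E3} is equivalent to $s(V)+\odd(\cH)<q$.}
\end{equation}
A \emph{dummy edge} is a new singleton or graph edge which uses up one unit at each of its vertices. Thus adding dummy edges keeps the maximum degree at most $q$.

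\section{Proof overview}\label{sec:overview}
We aim to colour $\cH$ with $q$ colours. As in~\cite{Kahn92,EFL,KKKMO}, the medium and large edges are coloured first, and most small edges are then coloured by a theorem of Kahn. The difficulty is that a vertex $v$ may be missed by only $s(v)$ classes, and $s(v)$ can be zero.

If $\cH$ is plane-like or has $t$ huge edges, then few vertices have high degree, and we can finish at these vertices one at a time by Hall's theorem.

Otherwise, we make every vertex equally constrained by adding dummy edges, and we try to turn every class into a perfect matching. We put aside a quasirandom reservoir of graph edges, an idea from~\cite{EFL}. By using dummy edges, we obtain such a reservoir even where $\cH$ has no graph edges. Kahn's theorem is applied so that each colour keeps a random set of vertices free of small long edges. Inside this set, alternating paths of length at most five complete the class. What remains is a regular graph which is almost bipartite, and we colour it using the theorems of Hall and K\"onig. Alternating paths and a bipartite remainder are used in a similar way for dense graphs by Perkovi\'c and Reed~\cite{PR} and by Vaughan~\cite{Vaughan}. Adding a vertex to make the order even is also standard; see e.g.~\cite{Shan}.

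For all this to work, each class must miss an even number of vertices. If units are plentiful, we give almost every class a singleton which can be dropped later if necessary. If units are scarce, then there are fewer long edges than colours, and we fix every parity in advance. The obstructions to this are~\ref{E3} and~\ref{E4}.

\section{Colouring large edges}\label{sec:large}
We use the following results.

\begin{theorem}[Kahn~\cite{Kahn96}]\label{kahn}
For all $r,\eps>0$ there exists $\xi>0$ such that every hypergraph with edges of size at most $r$, maximum degree at most $D$ and maximum codegree at most $\xi D$ has list chromatic index at most $(1+\eps)D$.
\end{theorem}

\begin{lemma}[Kang, Kelly, K\"uhn, Methuku and Osthus~\cite{KKKMO}]\label{quoted}
Let $\cH'$ be a hypergraph on $V$ with $\Delta_2(\cH')\le t$ whose edges all have size greater than $r_1$.
\begin{enumerate}[label=(\roman*)]
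\item If $\cH'$ is not plane-like, then $\chi'(\cH')\le(1-3\mu)tn$.
\item If $\cH'$ is plane-like, then its edges can be ordered and split into consecutive parts $\cH_3,\cH_2,\cH_1$, in this order, such that the following holds. Each edge of $\cH_3$ has size at least $(1-2\delta)\sqrt n$, each edge of $\cH_2$ meets at most $(1-\mu)tn$ earlier edges, each edge of $\cH_1$ meets at most $\gamma tn$ earlier edges, and $\cH_1$ contains all medium edges.
\item If all edges have size at least $(1-2\delta)\sqrt n$ and $\cH'$ is not a $t$-fold projective plane on $V$, then $\cH'$ has a colouring with $q$ colours in which every class has at most two edges.
\end{enumerate}
\end{lemma}

Part (i) is~\cite[Theorem 1.5]{KKKMO}, whose degree condition holds by~\eqref{degree}. The other parts are stated here in the form in which they are proved there. Part (ii) is~\cite[Lemma 4.2]{KKKMO}; its statement records only the bound $tn-2$ for $\cH_2$, which its proof deduces from the bound $(1-\mu)tn$. For (iii), the proof of~\cite[Lemma 5.1]{KKKMO} finds a matching of size at least $|\cH'|-q$ in the complement of the line graph, unless $\cH'$ consists of exactly $tn$ pairwise intersecting edges. In the latter case, $\cH'$ is a $t$-fold projective plane by~\cite[Theorem 1.6]{KKKMO}.

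The spare colours in (i) allow us to keep the classes small.

\begin{lemma}\label{split}
Suppose that $\cH$ is not plane-like, and let $\nu:V\to[0,\infty)$ satisfy $\nu(V)\le2$. The medium and large edges can be coloured with at most $(1-\mu)q$ colours, of which at most $\eta q/2$ appear on medium edges, so that each edge $e$ with $\nu(e)>\eta$ is alone in its class and every other class covers a set of weight at most $2\eta$.
\end{lemma}
\begin{proof}
Colour the large edges by Lemma~\ref{quoted}(i). By~\eqref{degree} and Theorem~\ref{kahn}, the medium edges can be coloured with at most $2q/r_1$ further colours. Give a new colour to each edge of weight more than $\eta$. Split the rest of each class greedily into parts of weight at most $2\eta$, all but one of which have weight more than $\eta$. By~\eqref{degree}, the total weight of all the edges is at most $2q/r_1$, so we create at most $2q/(\eta r_1)$ additional classes.
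\end{proof}

\section{The case of few small edges}\label{sec:few}
In this section we prove the following case of Theorem~\ref{reduced}.

\begin{lemma}\label{few}
Suppose that $\cH$ is not exceptional. If $\cH$ is plane-like or has at least $t$ huge edges, then $\chi'(\cH)\le q$.
\end{lemma}
\begin{proof}
The edges of size $(1\pm\delta)\sqrt n$ in the first case, and any $t$ huge edges in the second, occupy all but at most $3\delta t\binom n2$ slots. Hence the sizes of the small edges sum to at most $3\delta qn$. So the set $U$ of vertices lying in more than $q/100$ small edges satisfies $|U|\le300\delta n$.

Call an edge \emph{big} if its size exceeds $n/20$, and call a class \emph{big} if it contains a big edge. A big edge occupies more than $\binom n2/401$ slots. Thus there are fewer than $t$ big edges in the first case, and at most $1.1t$ in the second.

\begin{claim}\label{bigclasses}
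We can colour all medium and large edges, and some graph edges, with colours from $[q]$ so that:
\begin{enumerate}[label=(\roman*)]
\item at most $q/10$ colours appear on medium edges;
\item every class which is not big contains no small edge and covers at most $n/10$ vertices;
\item every vertex $v$ is missed by at most $s(v)$ big classes.
\end{enumerate}
\end{claim}
\begin{claimproof}
First suppose that $\cH$ is plane-like, and apply Lemma~\ref{quoted}(ii) to the medium and large edges. A $t$-fold projective plane occupies every slot, so $\cH_3$ is not one, since~\ref{E1} fails. Colour $\cH_3$ by Lemma~\ref{quoted}(iii). Then colour $\cH_2$ and $\cH_1$ greedily in the given order, using only the first $\lceil2\gamma q\rceil$ colours on $\cH_1$, and never adding to a class which covers more than $n/20$ vertices. This is possible because there are at most $20q/r_1$ such classes by~\eqref{degree}. Now (i) and (ii) hold, and (iii) holds since there are at most $t-1$ big classes.

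In the other case, apply Lemma~\ref{split} with $\nu\equiv1/n$. Then (i) and (ii) hold, and each big class is a single edge. Let $m$ be the number of big edges, so $t\le m\le1.1t$, and let $a:=m-t+1$. Then $a\le t$, and $a\le t-1$ if $t\geq2$. We obtain (iii) by adding graph edges to big classes. Only the vertices in $U_1:=\{v:s(v)<m\}\subseteq U$ need attention.

Let $U_0:=\{v:x(v)=0\}\subseteq U_1$. A vertex of $U_0$ lies in no long edge, is joined to every other vertex by $t$ graph edges, and has to be covered by $a$ big classes. Split $U_0$ into pairs, leaving one vertex $u_0$ if $|U_0|$ is odd. For each pair, add an edge joining it to each of the first $a$ big classes. If $u_0$ exists, $t\geq2$ and $|U_0|\geq3$, then also join $u_0$ to another vertex of $U_0$ in $a$ of the other $t-1$ big classes.

For each vertex $u\in U_1$ not yet treated, we choose a set $P_u\subseteq V\setminus(U_0\cup\{u\})$ which is contained in at most $s(u)$ big edges. First consider $u_0$, if it remains.
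\begin{itemize}
\item If $t=1$, let $P_{u_0}$ consist of one vertex lying neither in $U_0$ nor in the unique big edge. Such a vertex exists because~\ref{E4} fails.
\item If $t\geq2$, then $U_0=\{u_0\}$. Put any two other vertices in $P_{u_0}$. If $t$ big edges contain both, then these edges do not all equal $V\setminus\{u_0\}$, because~\ref{E2} fails. In this case add a vertex other than $u_0$ which lies outside one of them.
\end{itemize}
Every $u\in U_1\setminus U_0$ has $s(u)\geq t$, so we may let $P_u$ be any two vertices outside $U_1$. We choose all these sets to be disjoint.

Now treat the vertices in turn, starting with $u_0$. As long as $u$ is missed by more than $s(u)$ big classes, one of these has a big edge avoiding some $w\in P_u$. This class still misses $w$, and we add an uncoloured graph edge $uw$ to it. There are enough such edges. Indeed, $u_0$ needs at most $a\le t$ of them. A vertex $u\in U_1\setminus U_0$ needs at most $m-t\le0.1t$, and since $x(u)\le m-t$, it is joined to $w$ at least $0.8t$ times by~\eqref{excess}.
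\end{claimproof}

Let $m\le1.1t$ be the number of big classes. We will not use their colours again. By (iii), each vertex lies in at most $q-m$ edges outside these classes.

Let $\cH''$ consist of the uncoloured edges other than the graph edges between $U$ and $V\setminus U$. Then $\Delta(\cH'')\le q/2+t|U|\le0.6q$. Give $e\in\cH''$ the list of colours which appear neither on a big edge, nor on a medium edge, nor on a large edge meeting $e$. By (i) and~\eqref{degree}, each list has size at least $0.8q$.

To keep the classes small, we enlarge the edges before applying Theorem~\ref{kahn}. For $2\le j\le r_1$, let $m_j$ be the number of edges of size $j$ in $\cH''$. Take a set $X_j$ of $\lceil4m_j/q+\sqrt n\rceil$ new vertices, and add an independent uniformly random vertex of $X_j$ to each of these edges. With high probability the new vertices have degree at most $q/2$ and all codegrees are at most $2q/\sqrt n$. So by Theorem~\ref{kahn}, we can colour $\cH''$ from its lists with at most $|X_j|$ edges of size $j$ in each class. This adds at most $\sum_jj|X_j|\le13\delta n$ vertices to those covered by any class.

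Finally, for each $u\in U$ in turn, we colour the set $E_u$ of remaining edges at $u$. Let $C_u$ be the set of colours whose classes are not big and miss $u$. Then $|C_u|\geq|E_u|$, and $|C_u|\geq q-m-0.6q-q/r_1\geq q/3$. Each vertex outside $U$ has degree at most $q/50$, so each edge in $E_u$ can take at least $q/4$ colours of $C_u$. Each class which is not big covers at most $n/10+13\delta n+2|U|\le n/5$ vertices, so each colour in $C_u$ is unavailable for at most $tn/5<q/4$ edges of $E_u$. Hence Hall's condition holds both for subsets of $E_u$ of size at most $q/4$ and for larger ones. So we can give the edges of $E_u$ distinct available colours.
\end{proof}

\section{Completing a partial colouring}\label{sec:complete}
The following definition describes the partial colourings that we can complete.

\begin{definition}
A \emph{frame} for $\cH$ consists of a hypergraph $\cH^+$ obtained by adding dummy edges to $\cH$, a colouring of some of its edges with colours from $[q]$, a graph $G$ of uncoloured edges (the \emph{reservoir}), a set $Z$ of at most $3r_0$ vertices (the \emph{hubs}), and a set of at most $\eta q$ \emph{closed} colours. The other colours and their classes are \emph{open}. We require the following.
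\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} The uncoloured edges have sizes between $2$ and $r_1$, and have maximum codegree at most $2t$.
\item\label{F2} $G$ has multiplicity at most $t$. For all $v\in V$, all disjoint $X,Y\subseteq V$ and all $e\in\cH$ which are not huge,
\[
d_G(v)=2\rho q\pm\eta q/2,\qquad e_G(X,Y)\geq2\rho t|X||Y|-\eta qn,\qquad d_G(v,V\setminus e)\geq\rho\delta q.
\]
\item\label{F3} A class which covers more than $3\eta n$ vertices is closed. Moreover, it either covers $V$, or consists of an edge of $\cH$ which is not huge and at most one singleton.
\item\label{F4} Each vertex outside $Z$ is covered by at most $3q/r_0$ open classes, and at most $0.9q$ classes cover a hub. At least $\mu q$ open classes are \emph{blank}, that is, they are empty or consist of one singleton outside $Z$.
\item\label{F5} One of the following holds.
\begin{enumerate}[label=(\alph*)]
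\item $\cH^+$ is $q$-regular, all long edges are coloured, and every class misses an even number of vertices.
\item $Z=\varnothing$, and each vertex $v$ lies in at most $q+q/r_1-h(v)/3$ edges of $\cH^+$ of size at least two. Every class which is open or misses an odd number of vertices contains exactly one singleton, which we call \emph{flexible}. No vertex lies in more than $2q/r_0$ flexible singletons.
\end{enumerate}
\end{enumerate}
\end{definition}

\begin{lemma}\label{complete}
If $\cH$ has a frame, then $\chi'(\cH)\le q$.
\end{lemma}
\begin{proof}
We refer to the two alternatives in~\ref{F5} as cases (a) and (b).

\step{Step 1: Splitting the reservoir.}
Put each edge of $G$ in $R'$ independently with probability $\beta$. Let $A$ be a uniformly random set of $\lceil n/2\rceil$ vertices, let $B:=V\setminus A$, and let $R$ consist of the edges of $G\setminus R'$ between $A$ and $B$. By~\ref{F2}, with high probability, for all $v\in V$ and all $e\in\cH$ which are not huge,
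\begin{equation}\label{Rdeg}
d_R(v)=(1-\beta)\rho q\pm\eta q,\qquad d_{R'}(v)=2\beta\rho q\pm\eta q,\qquad d_{R'}(v,V\setminus e)\geq\beta\rho\delta q/2,
\end{equation}
and for all disjoint $X,Y\subseteq V$,
\begin{equation}\label{Rdense}
\begin{aligned}
e_{R'}(X,Y)&\geq2\beta\rho t|X||Y|-2\eta qn,\\
e_R(X,Y)&\geq\rho t|X||Y|-2\eta qn\quad\text{if $X\subseteq A$ and $Y\subseteq B$.}
\end{aligned}
\end{equation}
By~\ref{F4} and Chebyshev's inequality, with probability at least $1/2$, at least $\mu q/3$ blank classes cover no vertex of $B$. Fix an outcome with all these properties.

Let $D:=\lfloor(1+\beta)\rho q-10\eta q\rfloor$ and $k:=q-D$. By~\eqref{Rdeg}, every vertex satisfies
\begin{equation}\label{slack}
D+8\eta q\le d_{R\cup R'}(v)\le D+13\eta q.
\end{equation}
Choose $D$ blank classes which cover no vertex of $B$. Delete their singletons from $\cH^+$, and call the units which they used \emph{reserved}. We keep these $D$ colours for Step~6. Until then, we consider only the other $k$ colours.

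\step{Step 2: Edges at hubs.}
We colour all uncoloured edges outside $R\cup R'$ which meet $Z$, using open colours. Such edges exist only in case (a), so they are graph edges. At most $2t|Z|^2$ of them lie inside $Z$, and by~\ref{F4} we can give these distinct colours whose classes cover no hub. Colour the others greedily. This is possible because a hub lies in at most $k-8\eta q$ edges outside $R\cup R'$ by~\eqref{slack}, while any other vertex is covered by at most $3q/r_0+2t|Z|\le4q/r_0$ open classes throughout.

Let $W_c$ be the set of vertices now covered by the class of $c$. If $c$ is open, then $|W_c|\le4\eta n$.

\step{Step 3: The remaining edges outside $R\cup R'$.}
Let $\cH''$ consist of the uncoloured edges outside $R\cup R'$. Let $d_2(v)$ and $h'(v)$ be the numbers of graph edges and long edges of $\cH''$ at $v$. In both cases of~\ref{F5}, \eqref{slack} gives
\begin{equation}\label{load}
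d_2(v)+\tfrac43h'(v)\le q+q/r_1-d_{R\cup R'}(v)\le k-7\eta q.
\end{equation}
Let $K:=\lceil n^{1/10}\rceil$. Form sets $Y_1,\dots,Y_K$ by putting each vertex in each set independently with probability $1/4$. For $e\in\cH''$, let $J(e):=[K]$ if $e$ is a graph edge, and let $J(e):=\{j:e\cap Y_j=\varnothing\}$ if $e$ is long. With high probability, the following hold for all $v\in V$ and $j\in[K]$.
\begin{enumerate}[label=(Y\arabic*)]
\item\label{Y1} $|J(e)|\geq(1-\eta)(3/4)^{|e|}K$ for every long $e\in\cH''$.
\item\label{Y2} $\sum_e(4/3)^{|e|-1}\le h'(v)+\eta q$, where the sum is over the long edges $e\in\cH''$ with $v\in e$ and $(e\setminus\{v\})\cap Y_j=\varnothing$.
\item\label{Y3} $d_{R'}(v,Y_j)\geq\beta\rho q/4$.
\end{enumerate}
Indeed, \ref{Y1} follows from the Chernoff bound and a union bound over the at most $n^{r_1}$ possible vertex sets. The sum in~\ref{Y2} has expectation $h'(v)$, and one vertex affects it by at most $t(4/3)^{r_1}$, so McDiarmid's inequality applies. The same inequality gives~\ref{Y3}.

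Fix such sets. Independently, assign each $e\in\cH''$ to a uniformly random index in $J(e)$, and each open colour to a uniformly random index in $[K]$. By~\ref{Y1}, \ref{Y2}, \eqref{load} and $h'(v)\le q/2$, the expected number of edges at $v$ assigned to $j$ is at most
\[
\frac1K\left(d_2(v)+\frac{4(h'(v)+\eta q)}{3(1-\eta)}\right)\le\frac{k-4.5\eta q}{K}.
\]
So with high probability, for every $j$, the edges assigned to $j$ form a hypergraph of maximum degree at most $(k-4\eta q)/K$. Also with high probability, at least $(k-2\eta q)/K$ colours are assigned to each $j$, and each vertex outside $Z$ lies in $W_c$ for at most $5q/(r_0K)$ of them. No edge of $\cH''$ meets $Z$. Thus each edge $e$ assigned to $j$ has at least $(k-3\eta q)/K$ colours $c$ assigned to $j$ with $e\cap W_c=\varnothing$. The codegrees are at most $2t=o(q/K)$. So we can colour $\cH''$ from these lists by applying Theorem~\ref{kahn} once for each $j$.

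\step{Step 4: Singletons and parity.}
All edges outside $R\cup R'$ are now coloured. Suppose that $v$ has $b(v)$ reserved units and $f(v)$ other unused units. Then $v$ is missed by exactly $f(v)+b(v)+d_{R\cup R'}(v)-D$ classes. By~\eqref{slack}, at least $f(v)$ of these are open. Add a dummy singleton $\{v\}$ to $f(v)$ of these open classes, and do this for every $v$. Within each class, merge the new singletons in pairs into dummy graph edges, leaving at most one of them.

In case (a) we have $f\equiv0$, and only graph edges have been coloured, so every class still misses an even number of vertices. In case (b), delete the flexible singleton from every class which misses an odd number of vertices. It exists because closed classes have not changed.

Now every class misses an even number of vertices. The only unused units are the reserved ones and those just freed, and each vertex has at most $3q/r_0$ of them. So each vertex is missed by at most $14\eta q$ classes.

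For each colour $c$ whose class does not cover $V$, we define a set $T_c$. If $c$ is closed, let $T_c:=V\setminus W_c$. If $c$ is open and assigned to $j$, let $T_c$ be $Y_j\setminus W_c$ without the vertex of the unmerged new singleton, if there is one. By the definition of $J(e)$,
\begin{equation}\label{flex}
\text{each vertex of $T_c$ is missed by the class of $c$ or covered by a graph edge in it.}
\end{equation}
By~\ref{F3}, \eqref{Rdeg} and~\ref{Y3}, we also have $d_{R'}(v,T_c)\geq\beta^2q$ for all $v\in V$.

\step{Step 5: Making every class a perfect matching.}
We repeatedly augment a class along an alternating path of length one or five whose new edges come from $R'$. The edges which leave the class become uncoloured. Each edge of $R'$ is used at most once, and~\eqref{flex} is preserved. Call a vertex \emph{busy} once it has been an inner vertex of at least $\sqrt\eta q$ paths. We never use a busy vertex as an inner vertex.

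There are at most $7\eta qn$ augmentations, and each vertex is an end of at most $14\eta q$ of the paths. So at any time at most $28\sqrt\eta n$ vertices are busy. Moreover, at most $21\eta qn$ edges of $R'$ have been used, and at most $2\sqrt\eta q$ of these contain any given vertex.

Suppose that the class of $c$ misses a vertex. Then it misses two vertices $u$ and $v$. Each of them is joined by unused edges of $R'$ to at least $0.9\beta^2n$ vertices of $T_c$. If the class misses one of these neighbours, we add the corresponding edge.

Otherwise, by~\eqref{flex}, the class contains at least $0.4\beta^2n$ graph edges $ww'$ without busy vertices such that $u$ is joined to $w$ by an unused edge of $R'$. Similarly, it contains at least $0.4\beta^2n$ such edges $yy'$ with $v$ joined to $y$. Choose disjoint families of $\lceil\beta^2n/10\rceil$ edges of each kind. By~\eqref{Rdense}, more than $21\eta qn$ edges of $R'$ join the chosen vertices $w'$ to the chosen vertices $y'$. So one such edge $w'y'$ is unused, and we replace $ww'$ and $yy'$ by $uw$, $w'y'$ and $yv$.

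\step{Step 6: The last $D$ colours.}
All $k$ classes now cover $V$. So the uncoloured edges form a graph $F\supseteq R$ in which each vertex $v$ has exactly $D-d_F(v)$ unused units. This number is at most $a:=\lceil3q/r_0\rceil$. We make $F$ regular by adding dummy graph edges. Note that an even number of units can be split into pairs at distinct vertices whenever no vertex owns more than half of them.

If $n$ is even, then there are no unused units in case (a), and at least $D$ in case (b). Their number is even, so we can pair them up. If $n$ is odd, then in both cases there are $D$ reserved units, all in $A$. Add a new vertex $\infty$ with $D$ units to $B$, and pair $D-a$ of its units with reserved ones. The remaining units are even in number, there are at least $2a$ of them, and no vertex owns more than $a$. So we can pair them up too.

Now $F$ is $D$-regular and $|A|=|B|$. Hence $F[A]$ and $F[B]$ have equally many edges. Match the edges of $F[A]$ with those of $F[B]$, and call each matched pair an \emph{item}. Let $\ell:=\lceil2\sqrt\beta q\rceil$. If $\infty$ exists, it lies in at most $a$ items so far, and we make single edges from $\infty$ to $A$ into items until it lies in exactly $\ell$. By~\eqref{Rdeg}, any other vertex $v$ lies in at most $D-d_R(v)\le\beta q$ items.

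We colour the items with $\ell$ of the last $D$ colours, so that items of the same colour are vertex-disjoint. First give distinct colours to the items containing $\infty$. Then colour the others greedily, avoiding the at most $\sqrt\beta q$ colours which already appear on at least $\sqrt\beta n$ items. Each resulting class is a matching which covers $\infty$ (if it exists) and the same number of vertices in $A$ as in $B$, namely at most $3\sqrt\beta n$.

We extend these $\ell$ matchings in turn to perfect matchings, using unused edges of $R$. Let $A'\subseteq A$ and $B'\subseteq B$ be the sets missed by the current matching. By~\eqref{Rdeg}, each vertex of $A'\cup B'$ is joined by unused edges of $R$ to at least $\rho n/3$ vertices of $A'\cup B'$. If Hall's condition fails, then there are non-empty sets $X\subseteq A'$ and $Y\subseteq B'$ with $|X|+|Y|>|A'|$ and no unused edge of $R$ between them. The degree bound gives $|X|,|Y|>\rho n/3$. But then $e_R(X,Y)>\ell n$ by~\eqref{Rdense}, which is more than the number of used edges, a contradiction.

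The rest of $F$ is bipartite and $(D-\ell)$-regular, so K\"onig's theorem colours it with the remaining $D-\ell$ colours. We have only ever deleted dummy edges, so all of $\cH$ is now coloured.
\end{proof}

\section{Constructing a frame}\label{sec:frame}
In this section we prove the following lemma.

\begin{lemma}\label{frame}
If $\cH$ is neither exceptional nor plane-like and has fewer than $t$ huge edges, then $\cH$ has a frame.
\end{lemma}

Assume these hypotheses, and let $m\le t-1$ be the number of huge edges. For each huge edge, we \emph{set aside} one basic unit at every vertex outside it. Call a long edge $e$ \emph{needy} if it is not huge and $n-|e|$ is odd.

\begin{proposition}\label{needy}
The needy edges can be given distinct units, none of them set aside, so that each edge receives a unit at a vertex outside it.
\end{proposition}
\begin{proof}
Let $\cF$ be a non-empty set of needy edges, and let $I$ be their intersection. By Hall's theorem, it suffices to find $|\cF|$ units outside $I$ which are not set aside. If $|I|\le1$, then each $e\in\cF$ supplies at least $(|e|-1)(|e|-2)\geq2$ such units. So suppose that $|I|\geq2$, and hence $|\cF|\le t$.

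If $t=1$, then $\cF=\{e\}$ and $m=0$. There is a unit outside $e$, as otherwise~\ref{E4} holds. Now let $t\geq2$. Since $|I|<(1-\delta)n$, at least $(t-1-m)\delta n$ basic units outside $I$ are not set aside. Each huge edge has a vertex outside $I$, to which it supplies at least $n/2$ units. This gives at least $(t-1)\delta n\geq t$ units.
\end{proof}

The construction of the frame depends on the number $\sigma$ of extra units.

\subsection{Few extra units}
Suppose that $\sigma\le2.2n$. We construct a frame satisfying~\ref{F5}(a), with no closed colours. Let $h$ be the number of long edges. Then $h\le\sigma/3\le0.74n$, and every edge has size at most $2\sqrt n$. Let $Z:=\{v:x(v)>q/r_0\}$, so that $|Z|\le3r_0$.

\step{Step 1: Giving the hubs graph edges.}
A source is \emph{reducible} if it has exactly one vertex in $Z$ and is either an empty slot or an edge of size three. To \emph{reduce} it, we join this vertex to another vertex of the source by a dummy edge, using two of the units which the source supplies. Let $s'(v)$ be the current number of unused units at $v$, and let $\Lambda:=s'(Z)+h$. Each reduction lowers $\Lambda$ by one.

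The \emph{contribution} of a source to $\Lambda$ is the number of its unused units in $Z$, plus one if it is an edge. At most $t|Z|^2$ sources have two or more vertices in $Z$. Together with the basic units, they account for at most $q/1000$ of $\Lambda$. The contribution of any other source, reduced or not, is at most the number of its unused units outside $Z$. So we always have
\begin{equation}\label{outside}
s'(V\setminus Z)\geq\Lambda-q/1000.
\end{equation}
If such a source is reduced or is not reducible, then its contribution is also at most $3/8$ of the number of units it originally supplied; the worst case is an edge of size four. So reducing all reducible sources would give $\Lambda\le3\sigma/8+q/1000\le0.83q$. We reduce as few as possible subject to $\Lambda\le0.9q$.

\begin{claim}\label{afterreduction}
After these reductions, the following hold.
\begin{enumerate}[label=(\roman*)]
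\item The needy edges can be given distinct unused units, each outside the edge receiving it.
\item If $n$ is odd, then $s'(V)\geq q-\odd(\cH)$.
\item $s'(V\setminus\{v\})\geq s'(v)+h(v)$ for every $v\in V$.
\end{enumerate}
\end{claim}
\begin{claimproof}
For (iii), consider a source containing $v$. If it is not reduced, or if $v\in Z$, then it adds at least as much to the left side as to the right. The same is true of the basic units. This proves (iii) when $v\in Z$ or there was no reduction. If there was no reduction, then (i) and (ii) follow from Proposition~\ref{needy} and~\eqref{overfull}.

So suppose that there was a reduction. Then $\Lambda>0.9q-1$. Hence $s'(V\setminus Z)\geq0.89q$ by~\eqref{outside}, and at least $0.06q$ reducible sources were not reduced. Each $v\notin Z$ has $s'(v)+h(v)\le3q/r_0$, so (iii) holds for these vertices too. At most $\sigma/8\le0.28q$ long edges have even size, so $s'(V)+\odd(\cH)\geq0.89q+\Lambda-0.28q>q$, giving (ii).

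For (i), let $\cF$ and $I$ be as in the proof of Proposition~\ref{needy}. If $|I|\le1$, then there are at least $0.88q\geq h$ unused units outside $I$. Otherwise $|\cF|\le t$. At most $t|Z||I|=o(q)$ reducible sources meet $I\setminus Z$, and every other one which was not reduced supplies an unused unit outside $I$. This gives more than $t$ units.
\end{claimproof}

\step{Step 2: Distributing the units.}
Give each long edge its own colour. Call a colour \emph{odd} if its (possibly empty) class now misses an odd number of vertices. If $n$ is even, the odd colours are those of the $\odd(\cH)$ needy edges. If $n$ is odd, they are those of the needy edges together with all unused colours, and there are $q-\odd(\cH)$ of them. By (i) and (ii), we can give the odd colours distinct unused units, each at a vertex missed by the class receiving it. Since $s'(V)\equiv nq+\odd(\cH)\pmod2$, an even number of units is left over.

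Choose such an assignment, and a partition of the leftover units into pairs, so that as few pairs as possible have both units at the same vertex. Suppose that some pair has both units at $v$. Then every other pair contains a unit at $v$, since otherwise we could swap units between the two pairs. Similarly, if an odd colour received a unit outside $v$, then its long edge exists and contains $v$, since otherwise we could swap this unit with one from the pair. Hence $s'(V\setminus\{v\})\le s'(v)-2+h(v)$, contradicting (iii). So there is no such pair.

Turn each assigned unit into a dummy singleton of the corresponding colour, and turn each pair into a dummy graph edge. The resulting hypergraph $\cH^+$ is $q$-regular. At least $q-\Lambda\geq0.1q$ classes are blank, and we leave $\lceil q/50\rceil$ of them untouched. Colour the at most $2q$ edges coming from pairs greedily with the other colours, never adding to a class which already has at least $\sqrt n$ of them. This is possible because at any time at most $\Lambda\le0.9q$ classes cover a hub, and any other vertex $v$ is covered by at most $s'(v)+h(v)\le3q/r_0$ classes. Every class now misses an even number of vertices and covers at most $5\sqrt n$. Thus~\ref{F3}, \ref{F4} and~\ref{F5}(a) hold.

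\step{Step 3: The reservoir.}
The uncoloured edges are the graph edges of $\cH$ and the dummy edges from Step~1. They form a graph of multiplicity at most $t$, so~\ref{F1} holds. In this graph, each hub $z$ has degree $q-s'(z)-h(z)\geq0.1q$. By~\eqref{excess}, graph edges occupy all but at most $2q/r_0$ slots at any other vertex.

Let $G$ contain $\lfloor2\rho q\rfloor$ uncoloured edges from each hub to $V\setminus Z$, and each uncoloured edge inside $V\setminus Z$ independently with probability $2\rho$. With high probability the first two estimates in~\ref{F2} hold. The third follows from the first, since all edges have size at most $2\sqrt n$. This completes the frame.

\subsection{Many extra units}
Suppose that $\sigma>2.2n$. We construct a frame satisfying~\ref{F5}(b). First we show that there are many extra units even if we count only a few at each vertex. Let $x^*(v):=\min\{x(v),\lfloor q/r_0\rfloor\}$.

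\begin{claim}\label{spread}
We have $0.99\,x^*(V)\geq n+m\delta n$.
\end{claim}
\begin{claimproof}
Let $Q:=\{v:x(v)>q/r_0\}$. If $|Q|\geq3r_0$, then $x^*(V)\geq2q$, which suffices. So suppose that $|Q|<3r_0$. Give each empty slot weight $1$, and each slot occupied by an edge $e$ weight $(|e|-2)/(|e|-1)$. Then $x(v)$ is the total weight of the slots at $v$. For $v\in Q$, those inside $Q$ have total weight at most $3tr_0\le x(v)/100$. Hence $x(V\setminus Q)\geq0.99\,x(Q)$, and so $x^*(V)\geq x(V\setminus Q)\geq0.49\sigma$. The claim follows since $\sigma\geq\max\{2.2n,\,mn^2/2\}$.
\end{claimproof}

\step{Step 1: The reservoir.}
We first \emph{exclude} some slots. For each medium or large edge $e$, fix a simple graph on $e$ with all degrees $1$ or $2$, and exclude the corresponding slots occupied by $e$. By~\eqref{degree}, this excludes at most $2q/r_1$ slots at each vertex.

Next, for each small long edge $e$, choose a uniformly random vertex of $e$, and \emph{discard} the slots occupied by $e$ at that vertex. A slot which is not excluded survives with some probability $p\geq1/3$. If it survives, we \emph{select} it with probability $2\rho/p$. All these choices are independent. Thus every slot which is not excluded is selected with probability exactly $2\rho$.

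For each selected slot, put into $G$ the graph edge occupying it, or a new dummy edge on its two vertices if there is no such graph edge. Let $g(v)$ be the number of dummy edges at $v$. A long edge $e\ni v$ has at most $|e|-2$ selected slots at $v$. Hence $g(v)\le x(v)$ always holds, and we let the dummy edges use extra units. By~\eqref{excess}, we have $\mathbb E[g(v)]\le4\rho x(v)$.

The slots fall into mutually independent groups of size at most $r_1^2$. So by Hoeffding's inequality, among any $N$ given slots, the number selected differs from its mean by more than $y$ with probability at most $2\exp(-2y^2/(r_1^2N))$. Take $y=q/r_1$ for the sets of slots at one vertex which are counted by $d_G(v)$, $d_G(v,V\setminus e)$ and $g(v)$. Take $y=qn/r_1$ for the slots between two disjoint sets. A union bound shows that with high probability
\begin{equation}\label{dummydeg}
g(v)\le4\rho x(v)+q/r_1\quad\text{for all $v\in V$,}
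\end{equation}
and that~\ref{F2} holds and still holds after the deletion of any $8t/\eta^2$ edges of $G$.

Let $x^{**}(v):=\min\{x(v)-g(v),\lfloor q/r_0\rfloor\}$. If $x(v)>0$, then $x^{**}(v)\geq(1-g(v)/x(v))x^*(v)$. So the non-negative variable $x^*(V)-x^{**}(V)$ has expectation at most $4\rho x^*(V)$. By Markov's inequality, we may fix an outcome which in addition satisfies $x^{**}(V)\geq0.99\,x^*(V)$.

At least $(t-1)n-m\delta n$ basic units are not set aside. By Claim~\ref{spread}, we can therefore choose a set $\Sigma$ of exactly $q$ unused units, none of them set aside, with at most $2q/r_0$ at each vertex.

\step{Step 2: Medium and large edges.}
Let $\nu(v):=1/n+|\{\text{units of $\Sigma$ at }v\}|/q$. Then $\nu(V)=2$ and $\nu(v)\le3/r_0$. Colour the medium and large edges by Lemma~\ref{split}. Call an edge $e$ \emph{wide} if $\nu(e)>\eta$; note that huge edges are wide and small edges are not. For a wide edge $e$, the sum of $\nu(u)\nu(v)$ over ordered pairs of distinct $u,v\in e$ is at least $\eta^2/2$. These sums total at most $t\,\nu(V)^2=4t$, so there are at most $8t/\eta^2$ wide edges. Declare a colour closed if it appears on a medium or wide edge. There are at most $\eta q$ such colours.

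\step{Step 3: Singletons.}
Complete the class of each huge edge to a perfect matching with singletons, using the units set aside. To the class of each needy wide edge, add the singleton which uses the unit given by Proposition~\ref{needy}. If a dummy edge of $G$ uses that unit, we first delete that dummy edge. This deletes at most $8t/\eta^2$ edges. Now the class of every wide edge misses an even number of vertices.

At least as many units of $\Sigma$ remain as there are other colours in $[q]$. The class of each such colour covers the vertices of at most $2\eta q$ units of $\Sigma$, so at least $q/2$ remaining units are available to it. By~\eqref{degree}, each remaining unit is unavailable to at most $q/r_1$ of these colours. So Hall's condition holds both for sets of at most $q/2$ colours and for larger sets. Hence we can add one singleton to each of these classes, using distinct units of $\Sigma$.

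It remains to check the definition of a frame, with $Z:=\varnothing$. The uncoloured edges are the small edges of $\cH$ and the dummy edges of $G$, which gives~\ref{F1}. We have already seen~\ref{F2}, and~\ref{F3} follows from Lemma~\ref{split}. An open class covers a vertex $v$ only by a large edge or a singleton from $\Sigma$, so at most $3q/r_0$ open classes cover $v$. The at least $\mu q$ colours not used in Step~2 are open and blank. This gives~\ref{F4}. Finally, by~\eqref{excess} and~\eqref{dummydeg}, the number of edges of size at least two at $v$ is at most
\[
q-x(v)+g(v)\le q+q/r_1-h(v)/3,
\]
and all flexible singletons use units of $\Sigma$. So~\ref{F5}(b) holds, which completes the proof of Lemma~\ref{frame}.\qed

\section{Proofs of Theorems~\ref{main} and~\ref{reduced}}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{reduced}]
If $\cH$ is plane-like or has at least $t$ huge edges, apply Lemma~\ref{few}. Otherwise $\cH$ has a frame by Lemma~\ref{frame}, and so $\chi'(\cH)\le q$ by Lemma~\ref{complete}.
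\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\cH^-$ be obtained from $\cH$ by deleting all singletons. Colouring the singletons last shows that $\chi'(\cH)=\max\{\Delta(\cH),\chi'(\cH^-)\}$. By Theorem~\ref{reduced} and the lower bounds in Section~\ref{sec:examples}, it therefore suffices to show that every exceptional hypergraph $\cH$ satisfies $\chi'(\cH)\le tn$. By Theorem~\ref{reduced} again, it suffices to find a matching $M$ such that $\cH\setminus M$ is not exceptional.

In~\ref{E1}, \ref{E2} and~\ref{E4}, every slot is occupied. So if $M$ is non-empty, we only need to ensure that $\cH\setminus M$ fails~\ref{E3}. If $\cH$ itself fails~\ref{E3}, let $M$ consist of any one edge.

Otherwise~\eqref{overfull} gives $(t-1)n+\sigma<q$, that is, $\sigma<n-1$. At least $n-\sigma$ vertices satisfy $x(v)=0$, and any two of them are joined by a graph edge. So there is a non-empty matching $M$ of at least $(n-1-\sigma)/2$ graph edges. Deleting $M$ raises the number of extra units to at least $n-1$, and hence the total number of units to at least $q$. By~\eqref{overfull}, $\cH\setminus M$ fails~\ref{E3}, as required.
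\end{proof}

\end{document}
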